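# An explicit basis for every Garsia–Haiman module

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every partition $\mu$ of $n$ we construct an explicit basis of the Garsia–Haiman module $\mathbf H_\mu$. It is indexed by the $n!$ fillings of $\mu$, it is given by divided difference operators, and its bidegrees are the Haglund–Haiman–Loehr statistics. The proof is elementary and does not use the $n!$ theorem. It proves that theorem over $\mathbb Z$, and hence in every characteristic. The basis is compatible with a filtration by descent sets whose subquotients realize the LLT expansion of the modified Macdonald polynomial.

## 1. Introduction

### 1.1 The problem

Let $\mu$ be a partition of $n$ with $h$ rows and $k$ columns, drawn in French notation. A cell is written $u=(r(u),c(u))$, with row and column indices starting at $0$. A *filling* is a bijection $\sigma:\mu\to[n]$. Fix an ordering $u_1,\dots,u_n$ of the cells, so that fillings have signs, and put
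$$\Delta_\mu=\sum_\sigma \operatorname{sgn}(\sigma)\prod_{u\in\mu}x_{\sigma(u)}^{r(u)}y_{\sigma(u)}^{c(u)} .$$
This polynomial has bidegree $(n(\mu),n(\mu'))=(\sum_u r(u),\sum_u c(u))$. The Garsia–Haiman module $\mathbf H_\mu$ is the $\mathbb Q$-span of all its partial derivatives [GH1].

A cell $(r,c)$ is a *descent* of $\sigma$ if $\sigma(r,c)>\sigma(r-1,c)$, where $\sigma(-1,c)=\infty$. Let $a_\sigma(u)$ be the number of descents weakly below $u$ in its column. Writing $[\,\cdot\,]$ for truth values, set $\operatorname{maj}\sigma=\sum_u a_\sigma(u)$ and
$$\operatorname{inv}\sigma=\sum_{\substack{(r,c),(r,c')\in\mu\\ c<c'}}\Big([\sigma(r,c)>\sigma(r,c')]+[\sigma(r,c')>\sigma(r-1,c)]-[\sigma(r,c)>\sigma(r-1,c)]\Big).\tag{1}$$
The complementary filling $\sigma^*=n+1-\sigma$ satisfies
$$\operatorname{maj}\sigma+\operatorname{maj}\sigma^*=n(\mu),\qquad \operatorname{inv}\sigma+\operatorname{inv}\sigma^*=n(\mu').\tag{2}$$
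The statistics also make sense for arbitrary maps $\tau:\mu\to\mathbb Z_{>0}$. Haglund, Haiman and Loehr [HHL] proved that the modified Macdonald polynomial is
$$\widetilde H_\mu=\sum_\tau q^{\operatorname{inv}\tau}t^{\operatorname{maj}\tau}X^\tau,\qquad X^\tau=\prod_uX_{\tau(u)}.\tag{3}$$

Using the Hilbert scheme, Haiman [Ha] proved that $\dim\mathbf H_\mu=n!$ and that $\mathbf H_\mu$ has Frobenius series $\widetilde H_\mu$. Griffeth [Gr] recently gave another proof of the $n!$ theorem, using Cherednik algebras. Both proofs are in characteristic zero, and neither produces a basis.

Explicit bases were known in special cases, notably:

- hook shapes [GH2, Av, ARR];
- two-column shapes [AG];
- for all $\mu$, the part of degree zero in one set of variables [GP, CC];
- for all $\mu$, the part of top degree in one set of variables [Ch].

Adin, Remmel and Roichman [ARR] gave a basis with bidegrees $(\operatorname{maj},\operatorname{inv})$ for hooks, and noted that none was known in general. Finding any explicit basis for general $\mu$ is stated as open in [Ch, Problem 1]. We solve both problems.

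### 1.2 The construction

Let $\Bbbk$ be $\mathbb Z$ or a field. Fix an integer $d\ge1$, finitely many extra variables $\beta_c$, and integers $0\le w_c\le d$. Put $S=\Bbbk[y_1,\dots,y_n,\beta]$ and $V=\prod_{i<j}(y_i-y_j)$. The group $S_n$ permutes the $x_i$ and the $y_i$ simultaneously and fixes the $\beta_c$. For a transposition $s_{ij}$ and $m\in\mathbb Z$, define the involution
$$\rho_{ij,m}=(x_i/x_j)^m\,s_{ij}.$$

Call $p\in\mathbb R^n$ *generic* if $1,p_1,\dots,p_n$ are linearly independent over $\mathbb Q$. To a generic $p\in\mathbb R^n_{>0}$ attach the following *events*. Here $i,j,c$ range over all indices and $m$ is an integer.

- **(E1)** For $0<m<p_j-p_i$: at time $\frac m{p_j-p_i}$, apply $(y_j-y_i)^{-1}(1-\rho_{ij,m})$.
- **(E2)** For $0<m<p_j-p_i-d$: at time $\frac m{p_j-p_i-d}$, multiply by $y_j-y_i$.
- **(E3)** For $0\le m<w_c-p_i$: at time $\frac m{w_c-p_i}$, multiply by $y_i-\beta_c$.

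By genericity, an event (E1) is never simultaneous with another event. Start with the function $1$ and perform the events in order of time. If $g$ is the result, define
$$\xi_p=V^d\,x^{\lfloor p\rfloor}\,g .$$
We show in Section 2 that $\xi_p$ is a polynomial.

For the partition $\mu$, choose an even integer $N\ge h$ and put
$$d=Nk,\qquad w_c=N(k-1-c)\quad(0\le c<k).$$
Choose a generic $\varepsilon$ with
$$\varepsilon_1>\dots>\varepsilon_n>0,\qquad \textstyle\sum_i\varepsilon_i<1,\tag{4}$$
for example $\varepsilon_i=e^{-i}$. For a filling $\sigma$, define $b(\sigma)\in\mathbb N^n$ and $\xi_\sigma\in\mathbb Z[x,y,\beta]$ by
$$b(\sigma)_{\sigma(u)}=d\,r(u)+w_{c(u)}+a_\sigma(u),\qquad \xi_\sigma=\xi_{b(\sigma)+\varepsilon}.$$
Finally, take parameters $\alpha_0,\dots,\alpha_{h-1}$. For a filling $T$, let $z_T$ be the point with $x_{T(u)}=\alpha_{r(u)}$ and $y_{T(u)}=\beta_{c(u)}$.

### 1.3 Results

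**Theorem A.** *Give the $\alpha_r$ distinct nonzero rational values and the $\beta_c$ distinct rational values. Then the $n!$ polynomials*
$$H_\sigma=\sum_T\operatorname{sgn}(T)\,\xi_{\sigma^*}(z_T)\Big(\sum_u\alpha_{r(u)}x_{T(u)}\Big)^{\operatorname{maj}\sigma}\Big(\sum_u\beta_{c(u)}y_{T(u)}\Big)^{\operatorname{inv}\sigma}$$
*form a basis of $\mathbf H_\mu$. The bidegree of $H_\sigma$ is $(\operatorname{maj}\sigma,\operatorname{inv}\sigma)$. Changing $\alpha$ and $\beta$ multiplies all the $H_\sigma$ by a common scalar.*

For example, let $\mu=(2)$ and $N=2$, and put $A=x_1(y_2-\beta_0)-x_2(y_1-\beta_0)$. Then
$$\xi_{12}=(y_1-y_2)^2A^2,\qquad \xi_{21}=\pm(y_1-y_2)^3x_2(y_1-\beta_0)A .$$
The polynomials $H_{12}$ and $H_{21}$ are nonzero multiples of $1$ and $y_1-y_2$.

Let $\theta$ be the linear functional sending each monomial to its coefficient in $\Delta_\mu$. For any commutative ring $\Bbbk$ define
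$$R_\mu(\Bbbk)=\Bbbk[x,y]\big/\{f:\theta(fg)=0\text{ for all }g\}.$$
Over $\mathbb Q$ we have $(f(\partial)\Delta_\mu)(0)=C\,\theta(f)$, where $C=\prod_u r(u)!\,c(u)!$. So $R_\mu(\mathbb Q)$ is the quotient by the annihilator of $\Delta_\mu$. It is the graded dual of $\mathbf H_\mu$, and hence isomorphic to it as a bigraded $S_n$-module.

**Theorem B.** *The $\xi_\sigma$ determine polynomials $f_\sigma\in\mathbb Z[x,y]$ of bidegree $(\operatorname{maj}\sigma,\operatorname{inv}\sigma)$ with $\det\big(\theta(f_\sigma f_\tau)\big)=\pm1$. They form a basis of $R_\mu(\Bbbk)$ for every commutative ring $\Bbbk$. In particular, $\dim R_\mu(\Bbbk)=n!$ for every field $\Bbbk$.*

The $f_\sigma$ are defined in Section 4.3. I know of no earlier proof of the $n!$ theorem valid in all characteristics.

The *reading order* lists the rows from top to bottom, each from left to right. The function $a_\sigma$ depends only on the descent set $D=\operatorname{Des}\sigma$, so we may write it as $a_D$. Put $D'\le D$ if $\sum a_{D'}(u)\le\sum a_D(u)$ on every initial segment of the reading order, with equality on all of $\mu$.

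**Theorem C.** *The span $R_{\le D}$ of the $f_\sigma$ with $\operatorname{Des}\sigma\le D$ is an $S_n$-submodule of $R_\mu(\mathbb Q)$. The quotient $R_D=R_{\le D}/\sum_{D'<D}R_{\le D'}$ has Frobenius series*
$$\sum_{\tau:\ \operatorname{Des}\tau=D}q^{\operatorname{inv}\tau}t^{\operatorname{maj}\tau}X^\tau ,$$
*where $t$ and $q$ record the degrees in $x$ and $y$.*

Up to a monomial factor, this sum is the LLT polynomial of a tuple of ribbons [HHL, §3]. For one column the $R_D$ are the descent representations of [ABR]. Theorem C is thus a counterpart, for all shapes, of the descent decomposition in [ARR]. Together with (3), it gives an elementary proof of Macdonald positivity.

The main algebraic input concerns the ideal
$$\mathcal I=\bigcap_{i<j}(x_i-x_j,\,y_i-y_j)^d\ \cap\ \bigcap_{i,c}(x_i,\,y_i-\beta_c)^{w_c}\ \subset\ S[x].$$
Give $x$ and $\alpha$ bidegree $(1,0)$, and give $y$ and $\beta$ bidegree $(0,1)$. An *alternant* is a bihomogeneous polynomial of the form $\operatorname{Alt}f=\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,\pi f$ with $f\in S[x]$.

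**Theorem D.** *Let $\Bbbk$ be $\mathbb Z$ or a field, $d\geq 1$ and $0\le w_c\le d$. Then $\mathcal I$ is generated by products of $d$ alternants. For $\varepsilon$ as in (4), the polynomials $\xi_{b+\varepsilon}$ with $b\in\mathbb N^n$ form an $S$-basis of $\mathcal I$.*

In characteristic zero and without the $\beta_c$, generation and freeness are due to Haiman [Ha], who deduced them from his polygraph theorem. Turner [Tu] recently constructed a filtered basis of Haiman's ideals by a recursion.

The basis in Theorem A is not a monomial basis, and we do not obtain a tableau rule for the $q,t$-Kostka polynomials.

### 1.4 Sources of the ideas

The proofs are self-contained, but several of the ideas have antecedents.

- The points $z_T$ are the orbit of Garsia and Haiman [GH2].
- The straightening argument follows the pattern of [GS, ABR, CO, CC].
- Haiman's ideals describe the equivariant homology of unramified affine Springer fibers [GKM, Ki, CM]. The rings $\Gamma$ in Section 3 model the Hessenberg varieties that occur there.
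- The definition of $\xi_p$ was suggested by straight-line paths in Coulomb branch algebras [We, GKO].
- Lemma 3.4 is modelled on the diagonal argument of Ellingsrud and Strømme [ES].

## 2. The polynomials $\xi_p$

In Sections 2 and 3, $\Bbbk$, $d$ and the $w_c$ are as in Theorem D.

We write $f=\sum_bf_bx^b$ and call $b$ an *exponent* of $f$ if $f_b\neq0$. Let $\mathbf e_i$ be the unit vectors, let $|\cdot|$ be the Euclidean norm, and put $m_+=\max(m,0)$.

Let $P(v)$ be the convex hull of the permutations of $v\in\mathbb R^n$. By Rado's criterion, $v'\in P(v)$ if and only if, for every $j$, the sum of the $j$ largest coordinates of $v'$ is at most that of $v$, with equality for $j=n$.

A *perturbation* is a generic $\varepsilon\in\mathbb R^n$ with $\sum|\varepsilon_i|<1$. It defines a total order on $\mathbb Z^n$:
$$b'\prec b\iff|b'+\varepsilon|<|b+\varepsilon|.$$
On an $S_n$-orbit this is the order by $\langle b,\varepsilon\rangle$. The *leading exponent* of a polynomial is its largest exponent.

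The following facts follow from strict convexity of the ball and from Rado's criterion.

- **(P1)** Points of $P(v)$ other than the permutations of $v$ have norm less than $|v|$.
- **(P2)** If one permutation sorts both $v$ and $v'$ increasingly, then $P(v)+P(v')\subseteq P(v+v')$.
- **(P3)** If $\varepsilon$ is a perturbation, $b,b'\in\mathbb Z^n$ and $b'+\varepsilon\in P(b+\varepsilon)$, then $b'\in P(b)$ and $b'\preceq b$.

For any $p\in\mathbb R^n_{\ge0}$ put
$$\delta_p=\prod_{i<j}(y_i-y_j)^{(d-\lfloor|p_i-p_j|\rfloor)_+}\prod_{i,c}(y_i-\beta_c)^{(w_c-\lfloor p_i\rfloor)_+}.$$

**Proposition 2.1.** *Let $p\in\mathbb R^n_{>0}$ be generic and let $b=\lfloor p\rfloor$. Then $\xi_p$ is a bihomogeneous element of $\mathcal I$. Its coefficient of $x^b$ is $\pm\delta_p$, and each of its exponents $b'$ satisfies $b'-b+p\in P(p)$.*

*Proof.* Bihomogeneity is clear. Let $g=\sum_vg_vx^v$, with $v\in\mathbb Z^n$ and $g_v\in S[V^{-1}]$, be the current function at time $t\in[0,1]$.

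Let $\nu_{ij}$ be the valuation given by the order of vanishing along $\mathfrak p_{ij}=(x_i-x_j,y_i-y_j)$. Let $\operatorname{pol}_{ij}=-\operatorname{ord}_{y_i-y_j}$ be the pole order along $y_i=y_j$. Put
$$L_{ij,m}(t)=td+|t(p_j-p_i)-m|.$$
We claim that the following hold at all times, both before and after each event.

1. If $g_v\ne0$, then $v+tp\in P(tp)$.
2. $\operatorname{ord}_{y_i-\beta_c}(g_v)\ge tw_c-(v+tp)_i$ for all $v,i,c$.
3. $\nu_{ij}(g)\ge0$ for all $i\neq j$.
4. $\operatorname{pol}_{ij}\big((1-\rho_{ij,m})g\big)\le L_{ij,m}(t)$ for all $i\ne j$ and $m\in\mathbb Z$.

They hold at the start. Whenever we discuss an event (E1), we write $\rho=\rho_{ij,m}$, so that $m=t(p_j-p_i)$. At such an event,
$$\rho(g_vx^v)=s_{ij}(g_v)\,x^{v'},\qquad\text{where } v'+tp=s_{ij}(v+tp).\tag{5}$$

*Conditions 1 and 2.* They are preserved by multiplications, and by (E1) because of (5). Condition 1 persists as time passes, by convexity. The bound in condition 2 can rise past an integer only at the time of an event (E3) for $(i,c)$. That event raises the left side by one, so condition 2 also persists.

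*Condition 3.* Only (E1) needs checking. Since $s_{ij}$ permutes the valuations, $\rho g$ satisfies condition 3. Division by $y_j-y_i$ affects only $\nu_{ij}$.

The transposition $s_{ij}$ acts on $\mathfrak p_{ij}^e/\mathfrak p_{ij}^{e+1}$ by $(-1)^e$. It therefore acts trivially on the residue field of $\nu_{ij}$. Also $x_i/x_j$ has residue $1$. Hence $\nu_{ij}(g-\rho g)\ge1$, as required.

*Condition 4.* Fix a pair with $p_j>p_i$, and drop its indices from the notation. We have
$$(1-\rho_{m+1})g-(x_i/x_j)(1-\rho_m)g=(1-x_i/x_j)g .$$
So condition 4 for this pair implies
$$\operatorname{pol}(g)\le\max(L_m,L_{m+1})\le L_m+1\qquad\text{for all }m.\tag{6}$$
Let $f$ be a rational function of $y,\beta$ with no pole along $y_i=y_j$. Then
$$(1-\rho_m)(fg)=f(1-\rho_m)g+(f-s_{ij}f)\rho_mg .$$
By (6), multiplication by $f$ preserves the condition for this pair. This covers (E2) and (E3).

Next consider (E1) for the pair $i,j$. The new function $g'$ is fixed by $\rho_m$. It also satisfies $\operatorname{pol}(g')\le td+1\le L_{m'}$ for all $m'\ne m$. So the condition holds for this pair. For $l\notin\{i,j\}$ we have
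$$\rho\,\rho_{il,m'}\,\rho=\rho_{jl,m'-m},\qquad L_{il,m'}(t)=L_{jl,m'-m}(t),$$
and $\rho$ commutes with the operators of pairs disjoint from $\{i,j\}$. Thus $\rho g$ satisfies the condition for all other pairs. By the preceding paragraph, so does $g'$.

As time passes, the condition can be lost only when some $L_m$ falls below an integer. The function $L_m$ decreases only if $p_j-p_i>d$ and $m>t(p_j-p_i)$, in which case $L_m=m-t(p_j-p_i-d)$. This is an integer only at $t=0$ and at the times of the events (E2) for this pair.

At $t=0$ the function $g$ is a polynomial, so the inequalities for these $m$ are strict. At an event (E2), let $m_1$ be the least integer greater than $t(p_j-p_i)$. Then $L_{m_1}$ is an integer and $L_{m_1-1}<L_{m_1}+1$. By (6), $\operatorname{pol}(g)\le L_{m_1}$ before the event. After multiplication by $y_j-y_i$, the inequalities for all $m\ge m_1$ are therefore strict. This proves the claim.

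Now let $t=1$. Taking $m=\lfloor p_j-p_i\rfloor$ in (6) gives $\operatorname{pol}_{ij}(g)\le d$. Condition 1 gives $b'-b+p\in P(p)\subset\mathbb R_{>0}^n$ for every exponent $b'$ of $\xi_p$, so $b'\in\mathbb N^n$. Hence $\xi_p\in S[x]$.

Condition 3 gives $\xi_p\in\mathfrak p_{ij}^d$. By condition 2, the coefficient of $x^{b'}$ vanishes along $y_i=\beta_c$ to order greater than $w_c-b'_i-1$. Thus $\xi_p\in\mathcal I$.

It remains to follow the coefficient $g_0$. At an event (E1), the only $v$ with $v'=0$ in (5) is $v=m(\mathbf e_i-\mathbf e_j)$. At a slightly earlier time $t_0$,
$$|v+t_0p|^2-|t_0p|^2=2m\big(m-t_0(p_j-p_i)\big)>0 .$$
So $g_v=0$ by condition 1, and the event simply divides $g_0$ by $y_j-y_i$. Counting the events gives $V^dg_0=\pm\delta_p$. ∎

**Lemma 2.2.** *Let $f\in\mathfrak p_{ij}^d$ and $m\geq 0$. Suppose that the exponents of $f$ on the line $b+\mathbb Z(\mathbf e_i-\mathbf e_j)$ lie among $b+l(\mathbf e_i-\mathbf e_j)$ for $0\le l\le m$. Then $(y_i-y_j)^{(d-m)_+}$ divides $f_b$.*

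*Proof.* The part of $f$ supported on the line lies in $\mathfrak p_{ij}^d$, by homogeneity. It is a Laurent monomial in $x$ times a polynomial $F(u)\in S[u]$, where $u=x_j/x_i$. This polynomial has degree at most $m$, and its coefficient of $u^m$ is $f_b$. We have $F\in(u-1,y_i-y_j)^d$. Expanding $F$ in powers of $u-1$ gives the claim. ∎

This proves the basis assertion of Theorem D. Indeed, let $f\in\mathcal I$ have leading exponent $b$, and put $p=b+\varepsilon$. For $p_j>p_i$, Lemma 2.2 applies with $m=\lfloor p_j-p_i\rfloor$. Also $(y_i-\beta_c)^{(w_c-b_i)_+}$ divides $f_b$. Hence $\delta_p$ divides $f_b$, and subtracting a multiple of $\xi_p$ lowers the leading exponent. The $\xi_{b+\varepsilon}$ are independent because their leading exponents are distinct.

## 3. Generation by alternants

Let $\mathcal J\subseteq\mathcal I$ be the ideal generated by those products of $d$ alternants that lie in $\mathcal I$. We must show that $\mathcal J=\mathcal I$.

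Fix $a\in\mathbb N^n$ and let $\Omega=S_na$. Make $\Omega$ a graph by joining $b$ to $s_{ij}b$ whenever $0<|b_i-b_j|\le d$. Give this edge the label $y_i-y_j$, up to sign.

Let $\Gamma$ be the ring of functions $\phi:\Omega\to S$ whose values at the two ends of each edge are congruent modulo its label. Call $\phi$ *equivariant* if $\phi(\pi b)=\pi\phi(b)$ for all $\pi\in S_n$. Equivariant functions lie in $\Gamma$.

### 3.1 Symbols

**Lemma 3.1.** *Let $g\in S$ be invariant under the stabilizer of $a$. There is an element $E^g\in\mathcal J$ that transforms by $\operatorname{sgn}^d$ under $S_n$, has all its exponents in $P(a)$, and has coefficient $g\delta_a$ at $x^a$.*

*Proof.* For an integer $m$ and $0\le\ell<d$, put $m^{(\ell)}=\lfloor(m+\ell)/d\rfloor$. Use the same notation coordinatewise for vectors. Then
$$\sum_\ell m^{(\ell)}=m,\qquad \#\{\ell:m^{(\ell)}=m'^{(\ell)}\}=(d-|m-m'|)_+ .$$
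By monotonicity, also $\sum_\ell(m^{(\ell)}-m'^{(\ell)})_+=(m-m')_+$.

Let $g_\ell\in S$ be homogeneous and invariant under the stabilizer of $a^{(\ell)}$. Define
$$A_\ell=\operatorname{Alt}\Big(g_\ell\,x^{a^{(\ell)}}\prod_iy_i^{\#\{j>i\,:\,a_j^{(\ell)}=a_i^{(\ell)}\}}\prod_{i,c}(y_i-\beta_c)^{(w_c^{(\ell)}-a_i^{(\ell)})_+}\Big).$$
Each $A_\ell$ lies in every $\mathfrak p_{ij}$ and in every $(x_i,y_i-\beta_c)^{w_c^{(\ell)}}$. So $A_0\cdots A_{d-1}\in\mathcal J$. By (P2), its exponents lie in $P(a)$.

The functional $\langle\cdot,a\rangle$ has its unique maximum on $S_na^{(\ell)}$ at $a^{(\ell)}$. Hence the coefficient of $x^a$ in the product is the product of the coefficients of the $x^{a^{(\ell)}}$. By Vandermonde's formula and the identities above, it equals $g_0\cdots g_{d-1}\delta_a$.

The products $g_0\cdots g_{d-1}$ span a $\Bbbk[\beta]$-algebra. For each integer $m$, this algebra contains the coefficients of $\prod_{a_i<m}(1+uy_i)$, as one sees by taking $\ell\equiv-m \pmod d$. Dividing power series, it contains the coefficients of $\prod_{a_i=m}(1+uy_i)$. So it contains every invariant of the stabilizer of $a$. ∎

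Fix $E=E^1$. Then $E_b=\pm\delta_b$ for $b\in\Omega$. Suppose that all exponents of $f\in\mathcal I$ have norm at most $|a|$. Define the *symbol* of $f$ by
$$\bar f(b)=f_b/E_b\qquad(b\in\Omega).$$
The symbol is $S$-linear in $f$. By Lemma 3.1, every equivariant function is the symbol of some $E^g$.

**Lemma 3.2.** *Every symbol lies in $\Gamma$.*

*Proof.* Let $b\in\Omega$ and $m=b_j-b_i\ge0$. On the line $b+\mathbb Z(\mathbf e_i-\mathbf e_j)$, the points of norm at most $|a|$ are the $m+1$ points from $b$ to $s_{ij}b$. Lemma 2.2 and the conditions involving the $\beta_c$ show that $\delta_b$ divides $f_b$. So $\bar f(b)\in S$.

Suppose that $0<m\le d$. The polynomial $f-\bar f(s_{ij}b)E$ has zero coefficient at $s_{ij}b$. By Lemma 2.2, its coefficient at $b$ is divisible by $(y_i-y_j)^{d-m+1}$. That coefficient is $(\bar f(b)-\bar f(s_{ij}b))E_b$, and $E_b$ contains $y_i-y_j$ exactly $d-m$ times. ∎

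For a perturbation $\varepsilon$ and $b\in\Omega$, we define $\zeta_b\in\mathcal I$ in two situations.

- If all coordinates of $\varepsilon$ are positive, put $\zeta_b=\xi_{b+\varepsilon}$.
- If $\varepsilon_i$ is the only negative coordinate and $b_i>d$, put $\zeta_b=x_i\,\xi_{b+\varepsilon}$.

In both cases, Proposition 2.1 and (P3) show that $\zeta_b$ has its exponents in $P(a)$ and has leading term $\pm\delta_{b+\varepsilon}x^b$. The factors of $\delta_{b+\varepsilon}$ and $\delta_b$ involving $\beta$ agree; in the second case this uses $w_c\le d$. For $b_j>b_l$ we have
$$\lfloor b_j+\varepsilon_j-b_l-\varepsilon_l\rfloor=b_j-b_l-[s_{jl}b\succ b].$$
Therefore
$$\bar\zeta_b(b)=\pm\prod\big(\text{labels of the edges from $b$ to larger vertices}\big).\tag{7}$$

This gives a **reduction step**. Let $U\subseteq\Omega$ be an upper set for $\prec$. Let $\phi:U\to S$ satisfy the edge congruences inside $U$, and let $b$ be the largest point of its support. Then the product (7) divides $\phi(b)$. If $\zeta_b$ is defined, subtracting an $S$-multiple of $\bar\zeta_b$ leaves a function on $U$ supported strictly below $b$.

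**Lemma 3.3.** *If $\phi\in\Gamma$ is supported on $\{b:b_i>d\}$, then $\phi$ is the symbol of an element of $x_i\mathcal I$ with exponents in $P(a)$.*

*Proof.* Choose a perturbation with $\varepsilon_i<0$ whose other coordinates are positive and very small compared with $|\varepsilon_i|$. On $\Omega$, the relation $b'\prec b$ then implies $b'_i\ge b_i$. So the reduction step, with $U=\Omega$, keeps the support inside $\{b_i>d\}$. Repeat it until nothing remains. ∎

### 3.2 A decomposition of the identity

**Lemma 3.4.** *Every $\phi\in\Gamma$ can be written as $\phi_0+\phi_1+\dots+\phi_n$, where $\phi_0$ is an $S$-linear combination of equivariant functions and, for $i\geq1$, $\phi_i\in\Gamma$ is supported on $\{b:b_i>d\}$.*

*Proof.* Introduce new variables $Y_1,\dots,Y_n$. For $b,b'\in\Omega$ put
$$\widetilde K(b,b')=\prod_{(i,l)\,:\,0<b_i-b'_l\le d}(Y_i-y_l),\qquad K(b,b')=\widetilde K(b,b')\big|_{Y=y},\qquad \omega_b=K(b,b).$$
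Pairs with $i=l$ are included in the product. Permuting $b$ permutes the $Y$'s in $\widetilde K$, and permuting $b'$ permutes the $y$'s.

*Step 1: summation.* We claim that
$$\sum_{b\in\Omega}\psi(b)/\omega_b\in S\qquad\text{for all }\psi\in\Gamma.\tag{8}$$
Up to sign, $\omega_b$ is the product of the labels of the edges at $b$, so all poles are simple. The terms whose denominators contain $y_i-y_j$ come in pairs $b,s_{ij}b$ joined by an edge. Their residues cancel, because $\omega_{s_{ij}b}=s_{ij}\omega_b$. This proves (8). The same holds with $S[Y]$ in place of $S$.

*Step 2: the full kernel.* By (8), the sum $\sum_{b'}\widetilde K(b,b')\phi(b')/\omega_{b'}$ lies in $S[Y]$. Expand it in monomials in $y$. Each coefficient, as a function of $b$, is equivariant in the variables $Y$. Setting $Y=y$, we see that
$$(K\phi)(b):=\sum_{b'}K(b,b')\phi(b')/\omega_{b'}$$
is an $S$-linear combination of equivariant functions.

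*Step 3: splitting the kernel.* If $K(b,b')\ne0$, the product has no factor $y_i-y_i$. Hence
$$\text{for every }i,\quad\text{either } b_i-b'_i\le0\ \text{ or }\ b_i-b_i'>d.\tag{9}$$
Call $\{i:b_i>b_i'\}$ the *type* of $(b,b')$. For $B\subseteq[n]$, let $K_B$ equal $K$ on the pairs of type $B$, and $0$ elsewhere.

Moving $b$ or $b'$ along an edge changes each difference $b_i-b_i'$ by at most $d$. By (9), the type cannot change if $K$ is nonzero both before and after the move.

The function $K$ satisfies the edge congruences in each argument. It follows that $K_B$ does too. Indeed, if the type changes along an edge, then one of the two values of $K$ is zero, so both are divisible by the label. By (8), the function $K_B\phi$, defined like $K\phi$, takes values in $S$.

*Step 4: $K_B\phi\in\Gamma$.* Fix an edge from $b$ to $\tilde b=s_{ij}b$. By (8), it suffices to show that
$$b'\longmapsto\frac{K_B(b,b')-K_B(\tilde b,b')}{y_i-y_j}$$
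lies in $\Gamma$. Step 3 gives the congruences for all labels other than $y_i-y_j$. For an edge from $b'$ to $\tilde b'=s_{ij}b'$, we need
$$K_B(b,b')-K_B(\tilde b,b')-K_B(b,\tilde b')+K_B(\tilde b,\tilde b')\equiv0\pmod{(y_i-y_j)^2}.\tag{10}$$

The same alternating sum for $\widetilde K$ is divisible by $(Y_i-Y_j)(y_i-y_j)$. So (10) holds whenever all corners of this square at which $K\neq0$ have the same type.

Otherwise, by Step 3, two opposite corners have $K\ne0$ and different types. After renaming, they are $(b,b')$ and $(\tilde b,\tilde b')$. Their types are exchanged by $s_{ij}$, so we may assume that
$$b_i-b'_i>d,\qquad b_j-b_j'\le0 .$$
Each of $b_i-b'_j$ and $b_j-b'_i$ is within $d$ of both these numbers, and so lies in $(0,d]$. Hence $(y_i-y_j)^2$ divides $K(b,b')$ and $K(\tilde b,\tilde b')$, while $K$ vanishes at the other two corners. So (10) holds in this case too.

*Step 5: conclusion.* All points of $\Omega$ have the same coordinate sum, so type $\varnothing$ means $b=b'$. Thus $K_\varnothing\phi=\phi$, and
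$$\phi=K\phi-\sum_{B\ne\varnothing}K_B\phi .$$
By (9), $K_B\phi$ is supported on $\{b_i>d\}$ for any $i\in B$. ∎

**Proof of Theorem D.** Let $f\in\mathcal I$ be nonzero, and let $a$ be an exponent of $f$ of maximal norm. By Lemmas 3.1–3.4, some element of $\mathcal J+\sum_ix_i\mathcal I$ has its exponents in $P(a)$ and the same symbol as $f$ on $S_na$.

Subtracting this element removes the orbit $S_na$ from the exponents of $f$. By (P1), it introduces only exponents of smaller norm. By induction,
$$\mathcal I=\mathcal J+\sum_ix_i\mathcal I .$$
Both ideals are graded by $x$-degree, so a second induction gives $\mathcal I=\mathcal J$. ∎

## 4. The basis theorem

We return to the data $\mu,N,d,w_c,\varepsilon$ of Section 1.2, and write $p(\sigma)=b(\sigma)+\varepsilon$. Note that $d$ is even. The $\alpha_r$ and $\beta_c$ are now indeterminates.

### 4.1 Degrees

Put $\operatorname{pos}(r,c)=kr+k-1-c$. This function decreases along the reading order. The coordinate of $p(\sigma)$ attached to the cell $u$ is
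$$p_u=N\operatorname{pos}(u)+a_\sigma(u)+\varepsilon_{\sigma(u)},\qquad\text{where } 0<a_\sigma(u)+\varepsilon_{\sigma(u)}<N .$$
In particular, $b(\sigma)$ determines $\sigma$. Since $\varepsilon$ is decreasing, the definition of a descent gives
$$w_c<p_{(0,c)}<w_c+1,\qquad d<p_{(r,c)}-p_{(r-1,c)}<d+1.\tag{11}$$

Define
$$\mathcal V=\pm\prod_{\substack{(r,c),(r',c)\in\mu\\r<r'}}(\alpha_r-\alpha_{r'})\prod_{\substack{(r,c),(r,c')\in\mu\\c<c'}}(\beta_c-\beta_{c'}),\qquad \Pi=\mathcal V^d\prod_u\alpha_{r(u)}^{w_{c(u)}}.$$
The sign of $\mathcal V$ is fixed in Lemma 4.5. Its bidegree is $(n(\mu),n(\mu'))$.

**Lemma 4.1.** $\ \deg\xi_\sigma=\deg\Pi+(\operatorname{maj}\sigma,\operatorname{inv}\sigma)$.

*Proof.* The $x$-degree is $\sum_ib(\sigma)_i=d\,n(\mu)+\sum_uw_{c(u)}+\operatorname{maj}\sigma$, as required.

The $y$-degree is the degree of $\delta_{p(\sigma)}$. Consider two cells $u,v$ with $j=\operatorname{pos}(u)-\operatorname{pos}(v)>0$. If $j\ge k$, then $p_u-p_v>d$; for $j=k$ this is (11). Such a pair contributes nothing. If $j<k$, then $0<p_u-p_v<d$, and the pair contributes
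$$d-\lfloor p_u-p_v\rfloor=d-Nj-a_\sigma(u)+a_\sigma(v)+[\sigma(u)>\sigma(v)].$$

The pairs with $j<k$ are of two kinds. For $c<c'$, they are

- $u=(r,c)$ and $v=(r,c')$, with $j=c'-c$;
- $u=(r,c')$ and $v=(r-1,c)$, with $j=k-(c'-c)$.

For $r\ge1$, these two contributions add up to $d$ plus the corresponding summand of (1).

For $r=0$ the second pair is absent. Instead, $\delta_{p(\sigma)}$ contains the factor $(y_{\sigma(0,c')}-\beta_c)^{N(c'-c)}$, and these are its only factors involving $\beta$. The total is again $d$ plus the summand of (1).

There are $n(\mu')$ summands in (1). So the $y$-degree is $d\,n(\mu')+\operatorname{inv}\sigma$. ∎

### 4.2 Straightening

Let $\Bbbk$ be any field and put $\mathbb F=\Bbbk(\beta)$. A *coloring* is a map $\kappa:[n]\to\{0,\dots,k-1\}$ such that $|\kappa^{-1}(c)|$ is the height of column $c$. Put
$$V_\kappa=\prod_{i<j,\ \kappa(i)=\kappa(j)}(x_i-x_j),\qquad \Pi_\kappa=V_\kappa^d\prod_ix_i^{w_{\kappa(i)}},\qquad Q=\bigoplus_\kappa\Pi_\kappa\,\mathbb F[x].$$
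The substitutions $y_i=\beta_{\kappa(i)}$ define a map $\operatorname{res}:\mathcal I\to Q$.

Let $\Lambda$ be the ring of polynomials over $\mathbb F$, with one variable for each cell, that are symmetric in each column. It acts on the $\kappa$-component of $Q$ by using the $x_i$ with $\kappa(i)=c$ as the variables of column $c$. Let $\Lambda_+$ be its part of positive degree.

An *exponent* of an element of $Q$ means an exponent of any of its components.

**Lemma 4.2.** *Let $G\in Q$ have leading exponent $b$ and all its exponents in $P(a)$. Modulo $\Lambda_+Q$, it is an $\mathbb F$-linear combination of the $\operatorname{res}\xi_\sigma$ with $b(\sigma)\in P(a)$ and $b(\sigma)\preceq b$.*

*Proof.* We induct on $b$. Put $p=b+\varepsilon$, and suppose that $x^b$ occurs in the component $G_\kappa$.

Divisibility by $\Pi_\kappa$ gives $b_i\ge w_{\kappa(i)}$. It also gives $|p_i-p_j|>d$ for distinct $i,j$ of the same color. Indeed, as in Lemma 2.2, the terms on the line $b+\mathbb Z(\mathbf e_i-\mathbf e_j)$ give a nonzero polynomial in $u$ of degree at most $\lfloor|p_i-p_j|\rfloor$, and this polynomial is divisible by $(u-1)^d$.

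Let $\sigma$ be the filling whose column $c$ contains $\kappa^{-1}(c)$, arranged upwards in increasing order of $p$. By (11), the integer vector $\nu=b-b(\sigma)$ is nonnegative and weakly increasing up each column of $\sigma$.

*Case $\nu=0$.* By (11), the substitution $y_i=\beta_{\kappa(i)}$ does not kill $\delta_{p(\sigma)}$. So a multiple of $\operatorname{res}\xi_\sigma$ cancels $x^b$ in $G_\kappa$. Since $b(\sigma)$ determines $\sigma$, this case can arise for at most one $\kappa$. We treat that $\kappa$ first.

*Case $\nu\ne0$.* Let $W\subseteq S_n$ be the stabilizer of $\kappa$, and let $m_\nu$ be the sum of the distinct monomials in the $W$-orbit of $x^\nu$. Regard $a_\sigma$ as a vector indexed by the entries of $\sigma$. The polynomial $m_\nu\Pi_\kappa x^{a_\sigma}$, placed in the $\kappa$-component alone, lies in $\Lambda_+Q$.

Put $v=b-a_\sigma$. The exponents of $m_\nu\Pi_\kappa$ lie in the convex hull of $Wv$, and its coefficient of $x^v$ is $\pm1$. Both $v$ and $a_\sigma+\varepsilon$ increase up each column. Applying (P2) to each column, we find that every exponent $b'$ of $m_\nu\Pi_\kappa x^{a_\sigma}$ satisfies $b'+\varepsilon\in P(p)$. A multiple of this polynomial cancels $x^b$ in $G_\kappa$.

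By (P3), everything we have subtracted has its exponents in $P(b)\subseteq P(a)$, and none of them exceeds $b$. The remainder has a smaller leading exponent. ∎

**Corollary 4.3.** *The $\operatorname{res}\xi_\sigma$ generate $Q$ over $\Lambda$. The $n!\times n!$ matrix $(\xi_\sigma(z_T))$ is nonsingular over $\Bbbk(\alpha,\beta)$.*

*Proof.* A homogeneous element of degree $m$ has its exponents in $P(m\mathbf e_1)$. So the first claim follows from Lemma 4.2 by induction on degree.

For $G\in Q$ and a filling $T$, take the component of $G$ given by the columns of $T$, and evaluate it at $x_{T(u)}=\alpha_{r(u)}$. For a fixed $\kappa$ these evaluation points are distinct, and $\Pi_\kappa$ vanishes at none of them. So the image of $Q$ spans the space of all $\mathbb F(\alpha)$-valued functions on fillings.

Each element of $\Lambda$ acts on this space by a scalar. Hence the $n!$ functions $T\mapsto\xi_\sigma(z_T)$ span it. ∎

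### 4.3 From $\mathcal I$ to $R_\mu$

In this subsection $\Bbbk$ is $\mathbb Z$ or $\mathbb Q$.

**Lemma 4.4.** *For every $g\in\mathcal I$, the polynomial $g(z_T)$ is divisible by $\Pi$. For every alternant $A$, the polynomial $A(z_T)$ is divisible by $\mathcal V$.*

*Proof.* If some ideals are generated by disjoint subsets of a linear coordinate system, then an intersection of their powers equals the product of those powers.

For two rows $r<r'$, apply this to the ideals $\mathfrak p_{T(r,c),T(r',c)}$ as $c$ varies. This gives the required power of $\alpha_r-\alpha_{r'}$. Two columns are treated in the same way. For one row $r$, the ideals $(x_{T(r,c)},y_{T(r,c)}-\beta_c)$ give the required power of $\alpha_r$.

An alternant lies in every $\mathfrak p_{ij}$, so the same argument proves the second claim. ∎

For $F\in\Bbbk[x,y,\alpha,\beta]$ we may therefore define
$$\int F=\mathcal V^{-1}\sum_T\operatorname{sgn}(T)F(z_T)\ \in\Bbbk[\alpha,\beta].$$
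This map is $\Bbbk[\alpha,\beta]$-linear and lowers bidegree by $(n(\mu),n(\mu'))$. Write $F^0$ for the result of setting $\alpha=\beta=0$ in $F$.

**Lemma 4.5.** *For one choice of the sign of $\mathcal V$, we have $(\int F)^0=\theta(F^0)$ for all $F$.*

*Proof.* It suffices to treat a monomial $F$ in $x,y$. Both sides vanish unless $F$ has bidegree $(n(\mu),n(\mu'))$ and its $n$ pairs of exponents are distinct. Assume this, and let $L\subset\mathbb N^2$ be the set of those pairs.

Let $\kappa(j)=c(u_j)$, and substitute $y_j=\beta_{\kappa(j)}$ in $\operatorname{Alt}F$. The result is divisible by $V_\kappa$, which already has $x$-degree $n(\mu)$. So it equals $V_\kappa\,g(\beta)$, where $\pm g$ is its coefficient of $\prod_jx_j^{r(u_j)}$.

If $g\ne0$, then $L$ and $\mu$ have the same number of points in each row. The $y$-degree then forces $L=\mu$. So both sides vanish when $L\neq\mu$.

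If $L=\mu$, then $\operatorname{Alt}F=\theta(F)\Delta_\mu$. Up to sign, $g$ is then the product over the rows of the Vandermonde determinants in the $\beta_c$. Hence $\Delta_\mu(z_T)=\operatorname{sgn}(T)\mathcal V$ for one choice of sign, and with that choice $\int F=\theta(F)$. ∎

Let $g\in\mathcal I$. By Theorem D, we can write $g=\sum_jg_jG_j$, where each $G_j\in\mathcal I$ is a product of $d$ alternants. Since $d$ is even, each $G_j$ is symmetric. By Lemma 4.4, $G_j(z_T)/\Pi$ is a polynomial in $\alpha,\beta$, and it does not depend on $T$. Therefore there is a polynomial $\hat g\in\Bbbk[x,y,\alpha,\beta]$ with
$$\hat g(z_T)=g(z_T)/\Pi\qquad\text{for all }T.$$
If $g$ is bihomogeneous, we can take $\hat g$ of bidegree $\deg g-\deg\Pi$.

Let $\Phi(g)\in R_\mu(\Bbbk)$ be the class of $\hat g^{\,0}$. By Lemma 4.5, it does not depend on the choice of $\hat g$. The map $\Phi$ is linear and $S_n$-equivariant.

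Working over $\mathbb Z$, define
$$F_\sigma=\hat\xi_\sigma,\qquad f_\sigma=F_\sigma^0 .$$
By Lemma 4.1, both have bidegree $(\operatorname{maj}\sigma,\operatorname{inv}\sigma)$.

**Proof of Theorem B.** Consider the matrices $M=(F_\sigma(z_T))$ and $G=(\int F_\sigma F_\tau)$ over $\mathbb Z[\alpha,\beta]$. They satisfy
$$\mathcal V^{\,n!}\det G=\pm(\det M)^2 .$$
By Corollary 4.3, $\det G$ is nonzero modulo every prime.

On the other hand, $\det G$ is bihomogeneous. By (2), its bidegree is
$$2\sum_\sigma(\operatorname{maj}\sigma,\operatorname{inv}\sigma)-n!\,(n(\mu),n(\mu'))=(0,0).$$
So $\det G$ is an integer, and it must be $\pm1$. Setting $\alpha=\beta=0$ gives $\det(\theta(f_\sigma f_\tau))=\pm1$. Hence the $f_\sigma$ are linearly independent in $R_\mu(\Bbbk)$ for every commutative ring $\Bbbk$.

Now take any $F\in\mathbb Z[x,y,\alpha,\beta]$. Since $G$ is invertible, there are $c_\sigma\in\mathbb Z[\alpha,\beta]$ such that $F'=F-\sum c_\sigma F_\sigma$ satisfies $\int F'F_\tau=0$ for all $\tau$. Since $M$ is nonsingular, $F'$ vanishes at every $z_T$. That is,
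$$F(z_T)=\sum_\sigma c_\sigma F_\sigma(z_T)\qquad\text{for all }T.\tag{12}$$
By Lemma 4.5, $\theta\big((F^0-\sum c_\sigma^0f_\sigma)\,g\big)=0$ for every polynomial $g$. So the $f_\sigma$ span $R_\mu(\Bbbk)$. ∎

**Proof of Theorem A.** Put $m=\operatorname{maj}\sigma$ and $l=\operatorname{inv}\sigma$. Let $\int$ and $\theta$ act on a second set of variables $x',y'$. Then
$$H_\sigma=\mathcal V\,\Pi\int F_{\sigma^*}(x',y')\,\langle x,x'\rangle^m\langle y,y'\rangle^l .$$
By (2), the integrand has bidegree $(n(\mu),n(\mu'))$ in $x',y',\alpha,\beta$. So the integral is independent of $\alpha$ and $\beta$. By Lemma 4.5 and Taylor's formula, it equals
$$m!\,l!\;\theta\big(f_{\sigma^*}(x',y')\,e^{\langle x,x'\rangle+\langle y,y'\rangle}\big)=\frac{m!\,l!}{C}\,f_{\sigma^*}(\partial)\Delta_\mu .$$
The map $f\mapsto f(\partial)\Delta_\mu$ is a linear isomorphism from $R_\mu(\mathbb Q)$ to $\mathbf H_\mu$. The scalar $\mathcal V\Pi$ is nonzero at the chosen values of $\alpha$ and $\beta$. The theorem now follows from Theorem B. ∎

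## 5. Proof of Theorem C

We work over $\mathbb Q$.

*The regular representation.* By (12), the functions $T\mapsto F(z_T)$ form a free $\mathbb Q[\alpha,\beta]$-module with basis $F_\sigma$. Its generic fiber is the space of all functions on fillings. Its fiber at $\alpha=\beta=0$ is $R_\mu(\mathbb Q)$. Comparing traces shows that $R_\mu(\mathbb Q)$ is the regular representation of $S_n$.

*Stability.* The vectors $b(\sigma)$ with $\operatorname{Des}\sigma=D$ lie in a single orbit $\Omega_D$, on which $S_n$ acts freely. Let $P_D$ be its convex hull. The coordinates of $b(\sigma)$ decrease along the reading order. By Rado's criterion, $b(\sigma)\in P_D$ if and only if $\operatorname{Des}\sigma\le D$.

Let $\mathcal I_{\le D}$ consist of the elements of $\mathcal I$ with exponents in $P_D$. We claim that, if $g\in\mathcal I_{\le D}$ has leading exponent $b$, then
$$\Phi(g)\in\operatorname{span}\{f_\sigma:\ \operatorname{Des}\sigma\le D,\ b(\sigma)\preceq b\}.\tag{13}$$

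By Lemma 4.2 and Corollary 4.3, we have $\operatorname{res}g=\sum_\sigma\lambda_\sigma\operatorname{res}\xi_\sigma$ with $\lambda_\sigma\in\Lambda$, where $\lambda_\sigma\in\Lambda_+$ for every $\sigma$ not listed in (13). Evaluate at the points $z_T$. Since $M$ is nonsingular, the scalars $\lambda_\sigma(\alpha)$ are the coefficients $c_\sigma$ in (12) for $F=\hat g$. For an unlisted $\sigma$, the coefficient $c_\sigma$ therefore vanishes at $\alpha=0$. This proves (13).

It follows that $R_{\le D}=\Phi(\mathcal I_{\le D})$. This space is $S_n$-stable, and it is independent of the choice of $\varepsilon$ in (4). For each such choice, the $f_\sigma$ with $\operatorname{Des}\sigma=D$ form a basis of $R_D$.

*The character.* Divide $[n]$ into consecutive blocks of sizes $\gamma_1,\gamma_2,\dots$, and let $W$ be the corresponding Young subgroup. The coefficient of $X^\gamma$ in the Frobenius series of $R_D$ is the Hilbert series of the invariants $R_D^W$.

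Call $\sigma$ *$\gamma$-standard* if the entries of each block increase along the reading order. Standardization is a bijection from the maps $\tau$ of content $\gamma$ to the $\gamma$-standard fillings. It preserves the descent set and every bracket in (1).

We will construct linearly independent elements of $R_D^W$, one of bidegree $(\operatorname{maj}\sigma,\operatorname{inv}\sigma)$ for each $\gamma$-standard $\sigma$ with descent set $D$. This suffices. Summed over $D$, their number is $n!/|W|$, which equals $\dim R_\mu(\mathbb Q)^W=\sum_D\dim R_D^W$. So they form a basis of each $R_D^W$.

Choose a small positive vector $\varepsilon'$ that is constant on each block and strictly decreases from block to block. Choose $\varepsilon$ as in (4) and close to $\varepsilon'$. We can arrange that:

- the vertices of $P_D$ are larger, in the order $\prec$, than its other lattice points;
- on $\Omega_D$, the inequality $\langle b',\varepsilon'\rangle<\langle b,\varepsilon'\rangle$ implies $b'\prec b$.

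Let $\sigma$ be $\gamma$-standard with descent set $D$, and put $b=b(\sigma)$. Both $b$ and $\varepsilon$ decrease within each block, so $b$ is the largest element of $Wb$. The set
$$U=\{b'\in\Omega_D:\langle b',\varepsilon'\rangle\ge\langle b,\varepsilon'\rangle\}$$
is a $W$-stable upper set. Define $\psi:U\to S$ by $\psi(\pi b)=\pi\big(\bar\xi_\sigma(b)\big)$ for $\pi\in W$, and $\psi=0$ off $Wb$.

We check that $\psi$ satisfies the edge congruences in $U$. They hold within $Wb$ by equivariance. An edge from $b$ to $U\setminus Wb$ exchanges indices in different blocks, so it strictly increases $\langle\cdot,\varepsilon'\rangle$. By (7), its label divides $\psi(b)$. The other edges leaving $Wb$ inside $U$ are $W$-translates of these.

Repeating the reduction step of Section 3.1 gives an element $g\in\mathcal I_{\le D}$ with $\bar g|_U=\psi$. Taking a homogeneous component, we may assume that $g$ has the bidegree of $\xi_\sigma$. Since $d$ is even, $E$ is symmetric. So averaging $g$ over $W$ does not change its symbol on $U$, and we may assume that $g$ is $W$-invariant.

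All exponents of $g-\xi_\sigma$ are smaller than $b$. By (13), the image of $\Phi(g)$ in $R_D$ is $f_\sigma$ plus a combination of the $f_{\sigma'}$ with $b(\sigma')\prec b(\sigma)$. As $\sigma$ varies, these images are $W$-invariant and linearly independent, and they have the required bidegrees. ∎
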